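\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\E}{\mathbb E}
\newcommand{\sT}{\mathsf T}
\newcommand{\sM}{\mathsf M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\bt}{\boldsymbol t}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\core}{core}

\title{Borel resummation of the critical point for self-avoiding walk and percolation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The critical points of the nearest-neighbor self-avoiding walk and of bond percolation on $\Zd$ have asymptotic expansions in powers of $1/(2d)$. We prove that the Borel transforms of these expansions continue analytically along the whole real axis, and that the Borel integrals recover the critical points to every exponential order in $d$.
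\end{abstract}

\section{Introduction}
Let $D(x)=\frac1{2d}\mathbf 1\{|x|=1\}$ for $x\in\Zd$, and let $o$ be the origin. We consider two models. For the self-avoiding walk, $\tau_p(x)$ is the sum of $(p/2d)^{|\omega|}$ over the self-avoiding walks $\omega$ from $o$ to $x$. For percolation, the bonds $\{x,y\}$ are independently open with probability $pD(y-x)$, and $\tau_p(x)$ is the probability that an open path joins $o$ to $x$. In both cases
\[
p_c=\sup\Big\{p:\sum_x\tau_p(x)<\infty\Big\}.
\]
Thus $p_c/(2d)$ is the reciprocal of the connective constant in the first model, and the percolation threshold in the second. Each has an asymptotic expansion $p_c\sim\sum_{i\ge0}\alpha_i(2d)^{-i}$ \cite{HS95,HGS05}. Our aim is to recover $p_c$ from the Borel transform
\begin{equation}
B(t)=\sum_{i=0}^\infty\frac{\alpha_i}{i!}\,t^i .
\end{equation}

\begin{thm}\label{thm:main}
For the self-avoiding walk and for percolation, $B$ converges near $0$ and extends holomorphically to a complex neighborhood of $\mathbb R$. For every $T>0$, as $d\to\infty$,
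\begin{equation}\label{eq:main}
p_c=2d\int_0^T e^{-2dt}B(t)\dd t+O(e^{-2dT}).
\end{equation}
\end{thm}

\begin{rmk}[Relation to Borel summability]
For the self-avoiding walk, Graham \cite{G10} conjectured that the Borel transform continues to a neighborhood of $[0,\infty)$, and that the Borel integral over $[0,\infty)$ equals the critical point. Theorem~\ref{thm:main} proves the first assertion. It proves the second to all exponential orders: there is no $c$ for which the Borel integral misses a correction of size $e^{-cd}$. We do not prove exact equality at fixed $d$. The constant in \eqref{eq:main} depends on $T$, and we do not know whether $B$ grows at most exponentially.
\end{rmk}

\begin{rmk}[Signs of the coefficients]
Suppose that the coefficients grow factorially, in the sense that $B$ is not entire. By Theorem~\ref{thm:main} and Pringsheim's theorem, both $\alpha_i$ and $(-1)^i\alpha_i$ then change sign infinitely often. A first sign change for the self-avoiding walk was found by enumeration in \cite{CLS07}.
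\end{rmk}

{\bf Earlier results on the $1/d$ expansion.}
The first terms were computed non-rigorously by Fisher and Gaunt \cite{FG64} for the self-avoiding walk, and by Gaunt and Ruskin \cite{GR78} for percolation. Existence to all orders is due to Hara and Slade \cite{HS95} and to van der Hofstad and Slade \cite{HGS05}, respectively. For the self-avoiding walk, Graham \cite{G10} bounded the remainder after $M$ terms by $C^MM!\,d^{-M}$. This gives analyticity of $B$ in some disc, and determines $p_c$ up to $e^{-cd}$ for one fixed $c>0$. For the exactly solvable spherical model, the critical point is a one-dimensional integral and the Borel sum can be read off from it \cite{GF74,G10}. Kawamoto \cite{K25} recently computed the expansion for oriented percolation through order $d^{-4}$, and raised the problem of Borel summation again.

{\bf Toward Borel summation without complex dimensions.}
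The route discussed in \cite{G10,K25} is to continue $p_c$ to complex $d$ and apply Sokal's criterion \cite{S80}. The difficulty is that the lace expansion is controlled by positivity, which is lost when $d$ is not an integer. We use only integer dimensions.

A Feynman diagram on $\Zd$ is an integral of the $d$-th power of a diagram on $\mathbb Z$. This is classical; see \cite{GF74,P95} for one-loop cases. We show that the Borel transforms of all bridgeless diagrams are holomorphic on a common neighborhood of $[-T,T]$, and that for a diagram with $E$ lines the transform is bounded by $C^E$ times the value of the diagram in dimension $2E$. We then expand in the number $l$ of self-intersections. The diagrammatic bound on the $l$-th Borel transform is $e^{Cl}$, which is not summable. However, a probabilistic estimate shows that the $l$-th term itself decays faster than any exponential in $l$. An argument modelled on Hartogs' lemma transfers this decay to the Borel transforms.

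The proof uses that the interaction is insensitive to the lengths of the lines of a diagram. In oriented percolation, two paths with the same endpoints must have equal lengths. Our theorem therefore does not cover the model of \cite{K25}.

\subsection{Organization of the paper}
Section~\ref{sec:lace} recalls the lace expansion and deduces Theorem~\ref{thm:main} from Propositions~\ref{prp:sum} and~\ref{prp:trunc}. Section~\ref{sec:prelim} contains three preliminary lemmas, two of which are proved in the appendix. Proposition~\ref{prp:sum} is proved in Section~\ref{sec:sum}. Proposition~\ref{prp:trunc} is proved in Section~\ref{sec:saw} for the self-avoiding walk and in Section~\ref{sec:perc} for percolation.

{\bf Notations.}
\begin{itemize}
\item $C$ denotes constants that may change from line to line. They never depend on $d$, on a diagram, or on a summation index.
\item On $\Zd$, $*$ is convolution, $\delta$ is its unit, and $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$. Norms of $\hat f$ refer to the uniform probability measure on $[-\pi,\pi]^d$.
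\item Once $T$ is fixed, $\cL b=\int_0^Te^{-du}b(u)\dd u$. We write $(x)_r=x(x-1)\cdots(x-r+1)$.
\item $I_0(\lambda)=\int_{-\pi}^{\pi}e^{\lambda\cos k}\frac{\dd k}{2\pi}$ and $g(\lambda)=\lambda-\log I_0(\lambda)$. The function $g$ is increasing and concave, $g(0)=0$, and $g(\lambda)=\frac12\log\lambda+O(1)$ as $\lambda\to\infty$.
\end{itemize}

\section{The lace expansion and admissible series}\label{sec:lace}
The lace expansion at $p=p_c$ produces a number $\hat\Pi=\sum_N(-1)^N\hat\Pi^{(N)}$, whose definition is recalled in Sections~\ref{sec:saw} and~\ref{sec:perc}. We use the following known facts.

\begin{thm}[{\cite[Section 2]{HS95}, \cite[Sections 2--3]{HGS05}, \cite[Theorem 1.1]{HHS08}}]
For large $d$, the series for $\hat\Pi$ converges absolutely, $1\le p_c\le1+C/d$, and
\begin{equation}\label{eq:pc}
p_c=1-\hat\Pi\quad\text{(self-avoiding walk)},\qquad p_c=1-p_c\hat\Pi\quad\text{(percolation)}.
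\end{equation}
Moreover, for $\frac12\le p<p_c$,
\begin{equation}\label{eq:ir}
0\le\hat\tau_p(k)\le\frac{C}{1-\hat D(k)}.
\end{equation}
\end{thm}

We treat the two models together by means of tree-indexed walks.

\begin{dfn}
A \emph{pattern} is a triple $(\sT,\sM,\sigma)$ of the following kind.
\begin{itemize}
\item $\sT$ is a finite rooted plane tree with at least one edge. Its vertices are ordered depth-first, and $\kappa_v$ is the number of children of $v$.
\item $\sM$ is a set of vertices containing the root and every $v$ with $\kappa_v\ne1$.
\item $\sigma$ is a partition of the vertex set.
\end{itemize}
Let $J(\sigma)$ be the number of vertices minus the number of blocks, and let $\sT/\sigma$ be the multigraph obtained by identifying each block to a point. The vertices that lie in $\sM$ or in a block of size at least two cut $\sT$ into paths, called \emph{lines}.
\end{dfn}

\begin{dfn}
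A real function $w$ on patterns, not depending on $d$, is \emph{admissible} if for some $A\ge1$:
\begin{itemize}
\item[(W1)] $w$ is unchanged when a line of length at least two is replaced by another line of length at least two;
\item[(W2)] $w=0$ unless $\sT/\sigma$ is bridgeless and $|\sM|\le AJ(\sigma)$;
\item[(W3)] $|w|\le A^{J(\sigma)}/\prod_v\kappa_v!$.
\end{itemize}
\end{dfn}

Let $X$ be the $\sT$-indexed simple random walk: it maps the root to $o$ and has independent increments with law $D$ along the edges. Let $\sigma_X$ be the partition into level sets of $X$, and put
\begin{equation}
\pi_n=\sum_{(\sT,\sM):\ \sT\text{ has $n$ edges}}\E\,w(\sT,\sM,\sigma_X).
\end{equation}

\begin{prp}\label{prp:sum}
Let $w$ be admissible and $T\ge4$. There are a convex open set $U\supset[-T,T]$ in $\mathbb C$ and a holomorphic function $b$ on $U\times\mathbb C$, with $b(0,m)$ independent of $m$, such that for every sufficiently large fixed $K$,
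\begin{equation}\label{eq:sum}
\sum_{n\le Kd}\pi_n\Big(1+\frac md\Big)^{-n}=\cL b(\cdot,m)+O(e^{-(T-2)d})
\end{equation}
as $d\to\infty$, locally uniformly in $m\in\mathbb C$.
\end{prp}

\begin{prp}\label{prp:trunc}
For each of the two models there is an admissible $w$ such that, for every $c>0$ and every sufficiently large fixed integer $K$,
\[
\hat\Pi=\sum_{n\le Kd}\pi_np_c^n+O(e^{-cd}).
\]
\end{prp}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Propositions~\ref{prp:sum} and~\ref{prp:trunc}]
Fix $T\ge4$ and write $p_c=(1+m_c/d)^{-1}$, so that $m_c=O(1)$. By \eqref{eq:pc}, $m_c=(d+\iota m_c)\hat\Pi$, where $\iota=1$ for the self-avoiding walk and $\iota=0$ for percolation. Put $b_0=b(0,m)$ and $\xi_c=m_c-b_0$. The two propositions and an integration by parts give
\begin{equation}\label{eq:fix}
\xi_c=\Psi(\xi_c)+O(e^{-(T-3)d}),
\end{equation}
where $\Psi(\xi)=\cL\psi(\cdot,\xi)$ and $\psi(u,\xi)=\partial_ub(u,b_0+\xi)+\iota(b_0+\xi)b(u,b_0+\xi)$.

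On compact sets $\Psi=O(1/d)$. Hence $\xi_c\to0$, and for large $d$ the map $\Psi$ is a contraction of $\{|\xi|\le\frac12\}$ with Lipschitz constant $O(1/d)$. Its fixed point $\xi_*$ satisfies $\xi_c=\xi_*+O(e^{-(T-3)d})$, and by Lagrange inversion
\[
\xi_*=\sum_{n\ge1}\frac1{2\pi in}\oint_{|\xi|=1}\frac{\Psi(\xi)^n}{\xi^n}\dd\xi .
\]

Shrink $U$ so that $|\psi|\le C$ on $U\times\{|\xi|\le1\}$, and let $(f_1\star f_2)(u)=\int_0^uf_1(v)f_2(u-v)\dd v$. By convexity $\psi^{\star n}$ is holomorphic on $U$. The convolution theorem, applied to $\psi\mathbf 1_{[0,T]}$, gives the second of the bounds
\begin{equation}\label{eq:conv}
|\psi^{\star n}(u)|\le\frac{C^n|u|^{n-1}}{(n-1)!},\qquad
\big|(\cL\psi)^n-\cL(\psi^{\star n})\big|\le\int_T^\infty e^{-du}\frac{C^nu^{n-1}}{(n-1)!}\dd u .
\end{equation}
The last integrals sum to $O(e^{-Td})$. Thus $\xi_*=\cL\varphi+O(e^{-Td})$ with $\varphi$ holomorphic on $U$ and independent of $d$. It follows that $m_c/d=\cL(b_0+1\star\varphi)+O(e^{-(T-3)d})$. Applying \eqref{eq:conv} in the same way to $p_c=\sum_{n\ge0}(-m_c/d)^n$, we obtain
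\begin{equation}\label{eq:beta}
p_c=1+\cL\beta+O(e^{-(T-3)d})
\end{equation}
with $\beta$ holomorphic on $U$.

By Watson's lemma, $\alpha_{i+1}=2^{i+1}\beta^{(i)}(0)$, so $B(t)=1+\int_0^{2t}\beta(u)\dd u$. As $T$ is arbitrary, $B$ continues to a neighborhood of $\mathbb R$. Given $T_0>0$, take $T=2T_0+4$. Then
\[
2d\int_0^{T_0}e^{-2dt}B(t)\dd t=1+\int_0^{2T_0}e^{-du}\beta(u)\dd u-e^{-2dT_0}B(T_0),
\]
which is $p_c+O(e^{-2dT_0})$ by \eqref{eq:beta}.
\end{proof}

\section{Preliminary estimates}\label{sec:prelim}
It is convenient to replace the cutoff $n\le Kd$ by a smooth one. Put
\begin{equation}
\rho_n(t)=e^{-dt}\frac{d^nt^{n-1}}{(n-1)!},\qquad Q_n^K(m)=\int_0^Ke^{-mt}\rho_n(t)\dd t .
\end{equation}
Note that $Q_n^\infty(m)=(1+m/d)^{-n}$ when $d>|m|$.

A \emph{diagram} $\cD$ consists of a rooted plane tree with $E\ge1$ edges, a partition $\sigma$ of its vertices whose quotient is bridgeless, and a set of edges called \emph{short}. Given lengths $\ell_e\ge1$, run an independent $\ell_e$-step simple random walk along each edge $e$. Let $P(\ell)$ be the probability that the resulting positions are constant on each block of $\sigma$. The value of the diagram is
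\[
V_\cD=\sum_{\ell:\ \ell_e=1\text{ for short }e}Q^K_{|\ell|}(m)\,P(\ell),\qquad|\ell|=\sum_e\ell_e .
\]

\begin{lmm}\label{lmm:diagram}
Given $T\ge4$, there are $K_0$ and a convex open $U\supset[-T,T]$ with the following property. To every diagram corresponds a holomorphic function $b_\cD$ on $U\times\mathbb C$, with $b_\cD(0,m)$ independent of $m$, such that for $K\ge K_0$, $|m|\le R$, $u\in U$ and $d\ge1$,
\[
|b_\cD(u,m)|\le C^EE^{-J(\sigma)},\qquad
|V_\cD-\cL b_\cD(\cdot,m)|\le C^EE^{-J(\sigma)}e^{-(T-1)d}.
\]
Here $C$ depends only on $T,K,R$.
\end{lmm}

\begin{proof}
{\it Step 1: factorization over coordinates.}
Let $(q_v)$ be Haar distributed on the group of $\mathbb R/2\pi\mathbb Z$-valued functions on the vertices that sum to zero on each block. For integers $(x_v)$, $\E e^{i\sum q_vx_v}$ is the indicator that $x$ is constant on blocks. Let $k_e$ be the sum of $q_v$ over the vertices that $e$ separates from the root. Since $e$ is not a bridge of the quotient, some block meets both sides of $e$. Hence \emph{each $k_e$ is uniformly distributed}.

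Take $d$ independent copies $k^{(i)}$ and put $c_e=\sum_{i=1}^d\cos k_e^{(i)}$, so that $P(\ell)=\E\prod_e(c_e/d)^{\ell_e}$. Let $\epsilon_e=0$ for short edges and $\epsilon_e=1$ otherwise. For $\bt\in[0,\infty)^E$ write $|\bt|=\sum_et_e$. Dirichlet's integral gives
\[
V_\cD=\int_{|\bt|\le K}e^{-(d+m)|\bt|}\,\E\prod_ec_ee^{\epsilon_et_ec_e}\dd\bt .
\]
For a set $F$ of edges, define
\[
Z_F(\bt)=\E\Big[\prod_{e\in F}\cos k_e\ \exp\sum_e\epsilon_et_e\cos k_e\Big],\qquad Z=Z_\varnothing .
\]
Let $W_r$ be the sum of $Z_{F_1}\cdots Z_{F_r}$ over the partitions $\{F_1,\dots,F_r\}$ of the edge set. Expanding $\prod_ec_e$ and grouping the edges that use the same coordinate, we get
\begin{equation}\label{eq:factor}
V_\cD=\sum_{r=1}^E(d)_r\int_{|\bt|\le K}e^{-(d+m)|\bt|}Z(\bt)^{d-r}W_r(\bt)\dd\bt .
\end{equation}

Characters have expectation $0$ or $1$, so all $Z_F$ and $W_r$ have nonnegative Taylor coefficients. In particular $Z\ge1$ in \eqref{eq:factor}. Also $Z_{\{e\}}(0)=0$, and a partition into $r$ sets has at least $2r-E$ singletons. So $W_r$ vanishes at $0$ to order at least $2r-E$.

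{\it Step 2: comparison with dimension $2E$.}
Revealing the positions in depth-first order shows that $P(\ell)\le(2d)^{-J(\sigma)}$. Also $\sum_\ell Q^K_{|\ell|}(0)\le(dK)^E/E!$. Apply these bounds and \eqref{eq:factor} with $d=2E$ and $m=0$. As $(2E)_r\ge E^r$, we find
\begin{equation}\label{eq:W}
\int_{|\bt|\le K}W_r(\bt)\dd\bt\le C^EE^{-r-J(\sigma)} .
\end{equation}

{\it Step 3: a uniform change of variables.}
Write $\bt=\lambda\theta$ with $|\theta|=1$, so that $\mathrm d\bt=\lambda^{E-1}\dd\lambda\dd\theta$. Put
\[
f_\theta(\lambda)=\lambda-\log Z(\lambda\theta)=-\log\E e^{-\lambda\zeta},\qquad\zeta=1-\sum_e\theta_e\epsilon_e\cos k_e .
\]
We have $0\le\zeta\le2$ and $\E\zeta=1$. For real $\lambda$, convexity and the uniformity of $k_e$ give $1\le Z(\lambda\theta)\le\sum_e\theta_eI_0(\epsilon_e\lambda)\le I_0(\lambda)$. Therefore
\[
g(\lambda)\le f_\theta(\lambda)\le\lambda,\qquad f_\theta'(\lambda)=\frac{\E\zeta e^{-\lambda\zeta}}{\E e^{-\lambda\zeta}}\ge e^{-2|\lambda|}\qquad(\lambda\in\mathbb R).
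\]
In particular $f_\theta^{-1}([-T,T])\subset[-T,g^{-1}(T)]$.

For complex $\lambda$ we have $|Z(\lambda\theta)|\le e^{|\lambda|}$. By Cauchy's estimates, $[-T,g^{-1}(T)]$ has a bounded convex neighborhood on which $f_\theta$ is holomorphic and $\operatorname{Re}f_\theta'\ge1/C$, uniformly in $\cD$ and $\theta$. There $f_\theta$ is injective. By Koebe's theorem, its inverse $\lambda_\theta$ is holomorphic on a bounded neighborhood $U_0$ of $[-T,T]$ that depends only on $T$. On $U_0$ the functions $\lambda_\theta$, $\lambda_\theta'$ and $1/Z(\lambda_\theta(u)\theta)=e^{u-\lambda_\theta(u)}$ are uniformly bounded. Choose $K_0\ge2$ with $|\lambda_\theta|\le K_0-1$, and define
\[
H_r(u,m)=\int\Big[\lambda^{E-1}e^{-m\lambda}Z(\lambda\theta)^{-r}W_r(\lambda\theta)\Big]_{\lambda=\lambda_\theta(u)}\lambda_\theta'(u)\dd\theta .
\]
By positivity of the coefficients, $|W_r(\lambda_\theta(u)\theta)|\le W_r(s\theta)$ for all $s\in[K-1,K]$. So \eqref{eq:W} gives
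\begin{equation}\label{eq:H}
|H_r(u,m)|\le C^EE^{-r-J(\sigma)}\qquad(u\in U_0,\ |m|\le R).
\end{equation}
The region $f_\theta(\lambda)\le T$ contributes $\sum_r(d)_r\cL H_r$ to \eqref{eq:factor}. By \eqref{eq:W}, the rest contributes at most $C^Ee^{-Td}\sum_rd^rE^{-r-J(\sigma)}$ in modulus.

{\it Step 4: integration by parts.}
Let $U\supset[-T,T]$ be convex and open with closure in $U_0$, and set $b_\cD=\sum_r(\partial_u)_rH_r$. For $j\le E$, Cauchy's estimates give $|(\partial_u)_jH_r|\le(CE)^j\sup_{U_0}|H_r|$ on $U$. With \eqref{eq:H}, this proves the bound on $b_\cD$.

By Step 1, $H_r$ vanishes at $u=0$ to order at least $2r-1\ge r$, and $\partial_mH_r$ to order at least $r+1$. Hence $b_\cD(0,m)$ does not depend on $m$, and $r$ integrations by parts leave no boundary term at $0$:
\[
(d)_r\cL H_r=\cL\big((\partial_u)_rH_r\big)-e^{-Td}\sum_{j<r}(d-j-1)_{r-j-1}\,(\partial_u)_jH_r(T,m).
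\]
The total error is at most $C^EE^{-J(\sigma)}(1+d/E)^Ee^{-Td}$, and $(1+d/E)^E\le e^d$.
\end{proof}

The next two lemmas are proved in Appendix~\ref{app}. The first says that self-intersections are costly. The second turns this into convergence in the Borel plane.

\begin{lmm}\label{lmm:moment}
Fix $Y,K'\ge1$. If $d$ is large enough, every tree $\sT$ with at most $K'd$ edges satisfies $\E Y^{J(\sigma_X)}\le e^d\prod_v\kappa_v!$.
\end{lmm}

\begin{lmm}\label{lmm:hartogs}
Let $T\ge4$ and let $U\supset[-T,T]$ be convex and open. For integers $l,d\ge1$, let $b_l$ be holomorphic on $U$ and let $P_l(d)\in\mathbb C$. Suppose that there are constants $C_1\ge1$ and $(C_Y)_{Y\ge1}$ such that, for all $l,d,Y$,
\begin{gather}
\sup_U|b_l|\le e^{C_1l},\qquad|P_l(d)-\cL b_l|\le e^{C_1l-(T-1)d},\label{eq:h1}\\
|P_l(d)|\le C_YY^{-l}e^{C_1d}.\label{eq:h2}
\end{gather}
Then $b=\sum_lb_l$ converges locally uniformly on $U$, and $\sum_lP_l(d)=\cL b+O(e^{-(T-2)d})$. The rate of convergence and the error bound depend only on $T$, $U$ and these constants.
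\end{lmm}

\section{Analysis of admissible series}\label{sec:sum}
We now prove Proposition~\ref{prp:sum}. Take $U$ and $K_0$ from Lemma~\ref{lmm:diagram}, and let $K\ge K_0$ and $|m|\le R$.

\subsection{Expansion in the number of self-intersections}
Call a vertex $v$ \emph{repeated} if an earlier vertex has the same position, and let $\phi_X(v)$ be the first such vertex. Consider any set $S$ of vertices and any map $\phi:S\to S^c$ with $\phi(v)<v$. Let $\sigma_\phi$ be the partition generated by $v\sim\phi(v)$, so that $J(\sigma_\phi)=|S|$. Define
\[
\Delta w(\phi)=\sum_{S_0\subset S}(-1)^{|S\setminus S_0|}w(\sT,\sM,\sigma_{\phi|_{S_0}}).
\]
By M\"obius inversion, $w(\sT,\sM,\sigma_X)$ is the sum of $\Delta w(\phi)$ over the restrictions $\phi$ of $\phi_X$. If $|S|=l$, then $|\Delta w(\phi)|\le(2A)^l/\prod_v\kappa_v!$. Identifying vertices creates no bridges, so by (W2), $\Delta w(\phi)=0$ unless $\sT/\sigma_\phi$ is bridgeless and $|\sM|\le Al$. Thus $\sum_n\pi_nQ_n^K(m)=\sum_{l\ge1}P_l(d)$, where
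\begin{equation}\label{eq:Pl}
P_l(d)=\sum_nQ_n^K(m)\sum_{(\sT,\sM):\ n\text{ edges}}\ \sum_{\phi:\,|S|=l}\Delta w(\phi)\,\mathbb P(\phi_X\text{ extends }\phi).
\end{equation}

We first check absolute convergence and \eqref{eq:h2}. There are at most $8^n$ pairs $(\sT,\sM)$ with $n$ edges, and $|Q_n^K(m)|\le e^{RK}(dK)^n/n!$. Hence
\[
\sum_lY^l|P_l(d)|\le e^{RK}\sum_n\frac{(8dK)^n}{n!}\max_{\sT:\ n\text{ edges}}\frac{\E(1+2AY)^{J(\sigma_X)}}{\prod_v\kappa_v!}.
\]
Let $K'=16eK(1+2AY)$. As $J(\sigma_X)\le n$, the $n$-th summand is at most $2^{-n}$ when $n>K'd$. By Lemma~\ref{lmm:moment}, the other summands total at most $e^{(8K+1)d}$ once $d$ is large in terms of $Y$. The finitely many remaining $d$ only affect $C_Y$. This proves \eqref{eq:h2}.

\subsection{Expansion into diagrams}
We claim that
\begin{equation}\label{eq:first}
\mathbf 1\{\phi_X\text{ extends }\phi\}=\prod_{v\in S}\mathbf 1\{X_v=X_{\phi(v)}\}\prod_{v\notin S}\Big(1-\sum_{a\in\phi(S),\,a>v}\mathbf 1\{X_v=X_a\}\Big).
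\end{equation}
Assume that the first product is $1$. Then $\phi_X$ extends $\phi$ exactly when no $a\in\phi(S)$ is repeated, and in that case the second product is $1$. Otherwise there are $a\in\phi(S)$ and $v<a$ with $X_v=X_a$. We may take $v\notin S$, replacing $v$ by $\phi(v)$ if needed. For the largest such $v$ the vertex $a$ is unique, since the smaller of two choices of $a$ would be a larger such $v$. So the factor at $v$ vanishes, and \eqref{eq:first} follows.

Expand the second product. Its terms are indexed by sets $S'\subset S^c$ and maps $\phi':S'\to\phi(S)$ with $\phi'(v)>v$. Each term is $(-1)^{|S'|}$ times the indicator that $X$ is constant on the blocks of the partition $\sigma$ generated by $\phi$ and $\phi'$. The map $\phi\cup\phi'$ has no cycle, because it takes values in $\phi(S)$ and can only move these vertices upward in the order. Therefore $J(\sigma)=l+|S'|$. If $\Delta w(\phi)\ne0$, then $\sT/\sigma$ is bridgeless.

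Now suppress all vertices of $\sT$ outside $\sM\cup S\cup\phi(S)\cup S'$. This leaves a tree with $E$ edges, each carrying a length $\ell_e\ge1$, where
\begin{equation}\label{eq:EJ}
l\le E,\qquad J(\sigma)\ge E-(A+1)l .
\end{equation}
By (W1), $\Delta w(\phi)$ depends on the lengths only through the indicators $\mathbf 1\{\ell_e=1\}$. It is thus a multilinear polynomial in them, whose coefficients have total modulus at most $3^E(2A)^l\le C^E$. Each monomial specifies a set of short edges. Summing over the lengths, we obtain
\[
P_l(d)=\sum_\cD a_{l,\cD}V_\cD
\]
with coefficients $a_{l,\cD}$ that do not depend on $d,m,K$.

Given $E$, there are at most $C^E$ choices of the tree and of the sets $\sM,S,\phi(S),S'$, and then at most $l^{J(\sigma)}$ choices of $(\phi,\phi')$. By \eqref{eq:EJ} and $(E/l)^l\le e^E$, we have $(l/E)^{J(\sigma)}\le e^{(A+1)E}(l/E)^E$. So for every constant $C$ there is $C'$ with
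\begin{equation}\label{eq:count}
\sum_\cD|a_{l,\cD}|\,C^EE^{-J(\sigma)}\le\sum_{E\ge l}\Big(\frac{C'l}{E}\Big)^E\le e^{C'l}.
\end{equation}
Together with Lemma~\ref{lmm:diagram} at $m=0$, this justifies the rearrangement above. It also shows that $b_l=\sum_\cD a_{l,\cD}b_\cD$ satisfies \eqref{eq:h1}.

By Lemma~\ref{lmm:hartogs}, $b=\sum_lb_l$ converges locally uniformly on $U\times\mathbb C$. It does not depend on $K$, the value $b(0,m)$ does not depend on $m$, and for every $K\ge K_0$,
\begin{equation}\label{eq:smooth}
\sum_n\pi_nQ_n^K(m)=\cL b(\cdot,m)+O(e^{-(T-2)d}).
\end{equation}

\subsection{Removal of the smooth cutoff}
Let $K\ge2K_0+1$. The weight $|w|$ is admissible, and its coefficients $\pi_n^+$ dominate $|\pi_n|$. Apply \eqref{eq:smooth} to $|w|$ with $m=0$ and with the two cutoffs $K_0$ and $2K+1$. Subtracting,
\begin{equation}\label{eq:diff}
\sum_n\pi_n^+\int_{K_0}^{2K+1}\rho_n(t)\dd t=O(e^{-(T-2)d}).
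\end{equation}
If $n>Kd$, then $\rho_n$ increases on $[0,2K_0]$. If $n\le Kd$ and $d\ge2R+2$, the logarithmic derivative of $e^{Rt}\rho_n(t)$ is at most $-1$ on $[2K,\infty)$. In either case
\[
\big|Q_n^{K_0}(m)-\mathbf 1\{n\le Kd\}Q_n^\infty(m)\big|\le C\int_{K_0}^{2K+1}\rho_n(t)\dd t .
\]
Now \eqref{eq:smooth} and \eqref{eq:diff} give \eqref{eq:sum}, and Proposition~\ref{prp:sum} is proved. \qed

\section{Analysis of $\hat\Pi$ for the self-avoiding walk}\label{sec:saw}
We begin with an estimate for long lines, valid for both models. Fix an integer $K\ge1$ and put
\begin{equation}\label{eq:h}
L=Kd,\qquad\gamma=\frac{g(K)}{16K},\qquad\tilde D=e^\gamma p_cD,\qquad h=\sum_{\ell=0}^{L-1}\tilde D^{*\ell}+\tilde D^{*L}*\tau_{p_c}.
\end{equation}
Since $\gamma L=g(K)d/16$, the exponential rate of $e^{-\gamma L}$ can be made as large as we wish by the choice of $K$.

\begin{lmm}\label{lmm:tilt}
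As $d\to\infty$, $\|h^{*3}\|_\infty=O(1)$, $\|(h-\delta)*h\|_\infty\to0$ and $\|\tilde D*h^{*3}\|_\infty\to0$.
\end{lmm}

\begin{proof}
The functions $e^{-s(1\pm\hat D)}$ both have integral $e^{-dg(s/d)}$. Using $|x|\le e^{-(1-|x|)}$ and the concavity of $g$, we get for $\ell\le L$
\[
\|\hat D^\ell\|_8^8\le2e^{-dg(8\ell/d)}\le2e^{-16\gamma\ell},\qquad
\|(1-\hat D)^{-1}\|_8^8=\int_0^\infty\frac{s^7}{7!}e^{-dg(s/d)}\dd s\le C .
\]
The last integral is nonincreasing in $d$ and finite for $d=17$. Also $\|\hat D^\ell\|_8\le(2d)^{-1/8}$ for $\ell\ge1$, and $e^\gamma p_c\le e^{3\gamma/2}$ for large $d$.

Replace $\tau_{p_c}$ in \eqref{eq:h} by $\tau_p$, where $\frac12\le p<p_c$. By \eqref{eq:ir}, H\"older's inequality and dominated convergence in $\ell$, we have $\|\hat h-1\|_4\to0$ uniformly in $p$. The three claims follow by Fourier inversion and H\"older's inequality. Finally let $p\uparrow p_c$, using $\tau_p\uparrow\tau_{p_c}$.
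\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:trunc} for the self-avoiding walk]
We recall the expansion of Brydges and Spencer \cite{BS85}, as presented in \cite[Chapters 3--4]{S06}. A set $\mathcal G$ of pairs $s<t$ in $\{0,\dots,n\}$ is \emph{connected} if the union of the intervals $(s,t)$ is $(0,n)$. When $\sT$ is the path $0,\dots,n$ and $\sM=\{0,n\}$, let $w$ be the sum of $(-1)^{|\mathcal G|}$ over the connected $\mathcal G$ each of whose pairs lies within a block of $\sigma$. Otherwise let $w=0$. By definition, $\hat\Pi=\sum_n\pi_np_c^n$.

Properties (W1) and (W2) are immediate. The lace resummation writes $w$ as a sum of terms in $\{0,\pm1\}$ indexed by the minimal connected sets (laces) among these $\mathcal G$. A lace is determined by its set of left endpoints and its set of right endpoints. Both are contained in a set of at most $2J(\sigma)$ times. Hence $|w|\le16^{J(\sigma)}$, which is (W3).

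A lace with $N$ pairs cuts the walk into $2N-1$ subwalks, each self-avoiding (a self-avoiding loop if $N=1$). If $n>L$, their lengths satisfy
\[
1\le e^{-\gamma L}\prod_ie^{\gamma\min(\ell_i,L)} .
\]
With the extra weight $e^{\gamma\min(\ell,L)}$, the generating function of a subwalk is at most $h$, and at most $h-\delta$ if the subwalk has at least one step. The convolution estimate that proves \cite[Theorem 4.1]{S06} applies to any nonnegative even functions on the lines. It bounds the resulting diagram by $\|h-\delta\|_\infty\|(h-\delta)*h\|_\infty^{N-1}$. As $h\ge\delta$, Lemma~\ref{lmm:tilt} gives $\sum_{n>L}|\pi_n|p_c^n\le Ce^{-\gamma L}$.
\end{proof}

\section{Analysis of $\hat\Pi$ for percolation}\label{sec:perc}
We recall the expansion of Hara and Slade \cite{HS90}, in the form given in \cite[Section 3]{HGS05}. We say that $v$ is connected to $x$ \emph{through} a set of sites $\Lambda$ if an open path joins them and every such path meets $\Lambda$. Let $E'(v,x;\Lambda)$ be the event that this holds, and that there is no pivotal bond $(u',v')$ for the connection from $v$ to $x$ with $v$ connected to $u'$ through $\Lambda$.

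Let $\vec u$ denote a list of $N\ge0$ directed bonds $(u_j,v_j)_{0\le j<N}$, called \emph{links}, together with a site $u_N$. We set $v_{-1}=o$, and require $u_0\ne o$ if $N=0$. Let $\omega=(\omega_0,\dots,\omega_N)$ consist of independent critical configurations, regarded as a set of open bonds with \emph{colors} $0,\dots,N$. Let $\tilde C_j$ be the cluster of $v_{j-1}$ in $\omega_j$ with the bond $\{u_j,v_j\}$ removed. Let $\Phi(\omega)$ be the indicator that $o$ and $u_0$ are doubly connected in $\omega_0$ and that $\omega_j\in E'(v_{j-1},u_j;\tilde C_{j-1})$ for $1\le j\le N$. Then
\begin{equation}\label{eq:PiN}
\hat\Pi^{(N)}=\Big(\frac{p_c}{2d}\Big)^N\sum_{\vec u}\E\,\Phi(\omega).
\end{equation}

We need the standard inclusion behind the diagrammatic bounds; see \cite[Section 3]{HGS05} or \cite[Section 4]{BCHSS05}. If $\Phi(\omega)=1$ and $N\ge1$, there are sites $t_j,y_j,z_j$ and open paths, bond-disjoint within each color, joining the following pairs:
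\begin{equation}\label{eq:witness}
\begin{array}{ll}
\text{color }0: & ou_0,\ oy_0,\ y_0u_0,\ y_0z_1;\\
\text{color }0<j<N: & v_{j-1}t_j,\ t_jz_j,\ z_ju_j,\ t_jy_j,\ y_ju_j,\ y_jz_{j+1},\\
\qquad\text{or} & v_{j-1}y_j,\ y_jt_j,\ t_jz_j,\ z_ju_j,\ t_ju_j,\ y_jz_{j+1};\\
\text{color }N: & v_{N-1}t_N,\ t_Nz_N,\ z_Nu_N,\ t_Nu_N .
\end{array}
\end{equation}
For $N=0$ there are two bond-disjoint paths from $o$ to $u_0$.

\subsection{Expansion in networks}
Fix $\vec u$ and a finite configuration $G=(G_0,\dots,G_N)$. Let $V_j$ consist of $v_{j-1}$ and the endpoints of the bonds of $G_j$, and put $V_{N+1}=\varnothing$. The colored bonds and the links form a multigraph with $\|G\|=|G|+N$ edges. We call $G$ a \emph{network} if this multigraph is bridgeless, each $(V_j,G_j)$ is connected and contains $u_j$, and $V_j\cap V_{j-1}\ne\varnothing$ for $1\le j\le N$. The paths in \eqref{eq:witness} form a network.

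An \emph{ear} of a network $G$ is a nontrivial self-avoiding path of one color $j$, with no bond in $G_j$, from $V_j$ to $V_j\cup V_{j+1}$. Adding an ear to a network gives a network.

A site of a network is a \emph{junction} if it is one of $o,u_j,v_j$, has degree at least three, or lies in two of the sets $V_j$. The junctions cut the multigraph into \emph{chains}. Let $J=J(G)\ge1$ be its number of edges minus its number of sites, plus one. At most $2J$ sites have degree three or more. The links connect the disjoint union of the graphs $(V_j,G_j)$, so $J\ge\sum_x(\#\{j:x\in V_j\}-1)\ge N$, the sum being over the sites of the network. Hence there are at most $7J$ junctions and fewer than $8J$ chains.

The next notion is a version of the extended backbone of \cite{HGS05}. The \emph{backbone} of color $j$ is the union of the self-avoiding paths in $\omega_j$ from $v_{j-1}$ to $u_j$. Let $\core(\omega)$ consist of the bonds of all backbones together with, for $j<N$, the bonds of the self-avoiding paths in $\omega_j$ from $v_{j-1}$ to a site of the backbone of color $j+1$. The core is increasing in $\omega$. The event $E'(v_{j-1},u_j;\Lambda)$ depends only on the backbone of color $j$ and its intersection with $\Lambda$. Therefore
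\begin{equation}\label{eq:core}
\Phi(\omega')=\Phi(\omega)\qquad\text{if }\core(\omega)\subset\omega'\subset\omega .
\end{equation}
We also have the following:
\begin{equation}\label{eq:ear}
\text{if $G\subset\omega$ is a network and $\core(\omega)\not\subset G$, then $\omega$ contains an ear of $G$.}
\end{equation}
Indeed, if some backbone path is not contained in $G$, take a maximal subpath of bonds outside $G$. If all backbones lie in $G$, do the same with a path of the second kind.

Define $c(G)=\sum_{G'\subset G}(-1)^{|G\setminus G'|}\Phi(G')$. If $c(G)\ne0$, then $G=\core(G)$, by \eqref{eq:core} and the monotonicity of the core. Moreover $G$ contains a network by \eqref{eq:witness}, so $G$ is itself a network by \eqref{eq:ear}. By M\"obius inversion,
\begin{equation}\label{eq:mobius}
\Phi(\omega)=\sum_{G\subset\omega,\ \|G\|\le L}c(G)\qquad\text{whenever }\|\core(\omega)\|\le L .
\end{equation}

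Let $G'$ be a network. For $G\subset G'$, a chain of $G'$ that is only partly in $G$ has no bond in $\core(G)$. So $\Phi(G)$ depends only on which chains of $G'$ lie wholly in $G$. Hence $c(G)=0$ unless $G$ is a union of such chains, in which case $c(G)$ is an alternating sum of $\Phi$ over sets of these chains. In particular
\begin{equation}\label{eq:cbound}
1+\sum_{G\subset G'}|c(G)|\le1+3^{8J(G')}\le4^{8J(G')},
\end{equation}
and $c(G')$ is unchanged when a chain of length at least two is replaced by another such chain.

\subsection{The admissible weight}
The definitions of network, $\Phi$ and $c$ make sense for abstract colored multigraphs with the distinguished vertices and links above. For an abstract network we also require that no two chains of length one and of the same color be parallel. Closed chains are allowed, but they force $c=0$, since they avoid the core.

A \emph{labelling} of a pattern is a choice of a vertex $u_N$ and of $N$ edges, the links, on the path from the root to $u_N$. The components that remain when the links are deleted receive the colors $0,\dots,N$ in order. An \emph{unfolding} of a network $G$ is a labelled pattern, with an identification of $\sT/\sigma$ with $G$ respecting root, labels and colors, such that:
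\begin{itemize}
\item every site that is not a junction has only one preimage;
\item $\sM$ consists of the root, $u_N$, the endpoints of the links, and the vertices with $\kappa_v\ne1$.
\end{itemize}
Its lines are then the chains of $G$, $J(\sigma)=J(G)$, and $|\sM|\le8J(G)$.

Every network has an unfolding: in each color take a spanning tree of chains, and detach one end of each remaining chain. Let $\nu(G)$ be the number of unfoldings. Like $c(G)$, it does not depend on the lengths of the chains of length at least two. Reordering children produces distinct unfoldings, so $\nu(G)\ge\prod_v\kappa_v!$ for each of them. Set
\[
w(\sT,\sM,\sigma)=\sum\frac{(-1)^Nc(G)}{\nu(G)},\qquad\bar w(\sT,\sM,\sigma)=\sum\frac{4^{8J(G)}}{\nu(G)},
\]
where the sums run over the labellings that make the pattern an unfolding of an abstract network $G=\sT/\sigma$. There are at most $|\sM|2^{|\sM|}$ of these. By the observations above, $w$ and $\bar w$ are admissible.

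The unfoldings of a network in $\Zd$ are exactly the labelled tree-indexed walks, subject to the two conditions above, whose image is that network. Conversely, a walk that contributes to $w$ or $\bar w$ either uses each bond at most once in each color, or has a closed chain of length two, in which case $c=0$. Writing $\bar\pi_n$ for the coefficients of $\bar w$, we conclude that
\begin{equation}\label{eq:pin}
(2d)^n\pi_n=\sum_{N,\vec u}\ \sum_{\|G\|=n}(-1)^Nc(G),\qquad(2d)^n\bar\pi_n\ge\sum_{N,\vec u}\ \sum_{\|G\|=n}4^{8J(G)},
\end{equation}
where $G$ runs over networks in $\Zd$.

\subsection{The truncation error}
\begin{proof}[Proof of Proposition~\ref{prp:trunc} for percolation]
We use the notation \eqref{eq:h}. Call a network \emph{small} if $\|G\|\le L$. By \eqref{eq:PiN} and \eqref{eq:pin},
\[
\Big|\hat\Pi-\sum_{n\le L}\pi_np_c^n\Big|\le\sum_{N,\vec u}\Big(\frac{p_c}{2d}\Big)^N\,\E\Big|\Phi(\omega)-\sum_{\text{small }G\subset\omega}c(G)\Big| .
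\]
By \eqref{eq:mobius}, we may assume that $\|\core(\omega)\|>L$. By \eqref{eq:ear}, ears can then be added to any small network in $\omega$ until it ceases to be small. So each small network in $\omega$ lies in a network $G'\subset\omega$ of one of two types:
\begin{itemize}
\item[(a)] $L<\|G'\|\le2L$;
\item[(b)] $G'$ is small and has an open ear longer than $L$.
\end{itemize}
By \eqref{eq:cbound}, the quantity inside the expectation is at most
\[
\Phi(\omega)\mathbf 1\{\omega\text{ contains no small network}\}+\sum_{G'\text{ of type (a) or (b)}}4^{8J(G')} .
\]

By \eqref{eq:pin}, type (a) contributes at most $\sum_{L<n\le2L}\bar\pi_np_c^n$. Apply Proposition~\ref{prp:sum} to $\bar w$ with $T=c+4$ and $m=m_c$, and with the cutoffs $K$ and $2K$. For large $K$, it shows that this sum is $O(e^{-cd})$ and that $\sum_{n\le L}\bar\pi_np_c^n=O(1)$.

In type (b) the ear uses no colored bond of $G'$, and there are at most $(L+1)^3$ choices of its color and endpoints. By the BK inequality, each choice has probability at most $\|(p_cD)^{*L}*\tau_{p_c}\|_\infty\le e^{-\gamma L}\|h\|_\infty$. So type (b) contributes $O(L^3e^{-\gamma L})$.

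Finally, suppose that $\Phi(\omega)=1$ and that $\omega$ contains no small network. The lengths of the paths in \eqref{eq:witness} then satisfy $N+\sum_i\min(\ell_i,L)\ge L$. Apply the BK inequality for each value of $(\min(\ell_i,L))_i$. The contribution is at most $e^{-\gamma L}$ times the sum of the diagrams \eqref{eq:witness}, with $h$ on each path and $\tilde D$ on each link. Put $\Delta=\|h^{*3}\|_\infty$ and $\tilde\Delta=\|\tilde D*h^{*3}\|_\infty$, and sum over the sites from color $N$ downward, as in \cite[Section 4]{BCHSS05}. Each alternative for a color $j\ge1$ costs at most $\tilde\Delta\Delta$, and color $0$ costs at most $\Delta$. By Lemma~\ref{lmm:tilt}, the contribution is at most
\[
e^{-\gamma L}\sum_{N\ge0}\Delta(2\tilde\Delta\Delta)^N=O(e^{-\gamma L}).
\]
It remains to take $K$ so large that $g(K)>16c$.
\end{proof}

\appendix
\section{Proofs of Lemmas~\ref{lmm:moment} and~\ref{lmm:hartogs}}\label{app}

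\subsection{Proof of Lemma~\ref{lmm:moment}}
Let $\sT$ have $n\le K'd$ edges. Call a site \emph{heavy} if it has more than $d^{3/4}$ neighbors in the range of $X$. Two sites have at most two common neighbors, so $j$ heavy sites force $n+1\ge jd^{3/4}-j^2$. For large $d$ this fails at $j=\lceil\sqrt d\,\rceil$. Hence there are at most $\sqrt d$ heavy sites.

Let $H$ be the set of vertices located at heavy sites, and let $J'$ be the number of repeated vertices whose parent is not in $H$. Since $J(\sigma_X)$ counts the repeated vertices and $Y^\kappa\le e^Y\kappa!$,
\[
Y^{J(\sigma_X)}\le Y^{J'}\prod_{v\in H}Y^{\kappa_v}\le Y^{J'}e^{Y|H|}\prod_v\kappa_v! .
\]

Reveal $X$ in depth-first order. A vertex counted by $J'$ steps onto an earlier position, from a site with at most $d^{3/4}$ neighbors among the earlier positions. Given the past, this has probability at most $d^{-1/4}$. Thus $\E Y^{2J'}\le(1+Y^2d^{-1/4})^n$.

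Next, a given set of $j$ vertices occupies at most $\sqrt d$ sites with probability at most $2^j(2\sqrt d)^{-(j-\sqrt d)}$. To see this, choose which of them are the first in the set to visit their site; each of the others must land on one of at most $\sqrt d$ known sites. Summing over the possible sets $H$,
\[
\E e^{2Y|H|}\le(2\sqrt d)^{\sqrt d}\big(1+e^{2Y}d^{-1/2}\big)^{n+1}.
\]
Both expectations are $e^{o(d)}$, and the Cauchy--Schwarz inequality completes the proof. \qed

\subsection{Proof of Lemma~\ref{lmm:hartogs}}
Choose $r\le1$ such that $U$ contains the closed disc of radius $2r$ about $0$. Fix $l$, write $b_l(u)=\sum_ja_ju^j/j!$, and let $M\ge1$ be an integer. By Cauchy's estimates,
\begin{equation}\label{eq:taylor}
\Big|b_l(u)-\sum_{j<M}\frac{a_ju^j}{j!}\Big|\le3e^{C_1l}\Big(\frac{|u|}r\Big)^M
\end{equation}
for $|u|\le r$. For real $u\ge r$, the same bound holds with $b_l\mathbf 1_{[0,T]}$ in place of $b_l$, by estimating the two terms separately.

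Fix an integer $\Omega\ge12e^3/r$. Integrate \eqref{eq:taylor} against $e^{-du}$ over $[0,\infty)$ and use \eqref{eq:h1}--\eqref{eq:h2}. For all integers $d\in[\Omega M,2\Omega M]$ this gives
\[
\Big|\sum_{j<M}a_jd^{-j-1}\Big|\le\eta:=C_YY^{-l}e^{2C_1\Omega M}+4e^{C_1l}(r\Omega)^{-M}.
\]
So the polynomial $q(x)=\sum_{j<M}a_j(\Omega M)^{-j-1}x^{M-1-j}$ has modulus at most $2^M\eta$ at the points $1+i/M$, $0\le i\le M$. By Lagrange interpolation, on the unit circle
\[
|q|\le2^M\eta\sum_{i=0}^M\frac{(3M)^M}{i!\,(M-i)!}\le(12e)^M\eta .
\]
Hence $|a_j|\le(\Omega M)^{j+1}(12e)^M\eta$ for $j<M$, and \eqref{eq:taylor} yields
\[
\sup_{|u|\le1/\Omega}|b_l(u)|\le2\Omega M(12e^2)^M\eta .
\]

Let $s$ be any positive integer. Take $M=sl$ and $Y=(r\Omega e^{2C_1\Omega})^s$. The last bound is then $O(le^{(C_1-s)l})$ as $l\to\infty$. Since $s$ is arbitrary and the disc does not depend on $s$, we conclude that $l^{-1}\log|b_l|\to-\infty$ uniformly on $\{|u|\le1/\Omega\}$. These subharmonic functions are at most $C_1$ on $U$. By the two-constants theorem, they tend to $-\infty$ uniformly on compact subsets of $U$. In particular $\sum_lb_l$ converges locally uniformly.

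By \eqref{eq:h1}, the terms with $l\le d/C_1$ contribute $O(e^{-(T-2)d})$ to $\sum_l|P_l(d)-\cL b_l|$. For $l>d/C_1$ we bound the two terms separately. The decay just proved, and \eqref{eq:h2} with $Y$ large, show that both sums are $O(e^{-Td})$. All estimates depend only on $T$, $U$ and the given constants. \qed

\end{document}
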